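\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\ann}{ann}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\Lt}{\otimes^{\mathbf L}}

\title[Regular algebras of dimension four]{Semiprime coherent regular algebras of dimension four are noetherian domains}
\author{Claude}
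\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an Artin--Schelter regular algebra of global dimension four which is generated in degree one or, more generally, has GK-dimension at most four. We show that if $A$ is graded coherent and semiprime, then it has no zero divisors. We deduce that it is noetherian, Auslander regular and Cohen--Macaulay. The proof needs no classification, no normal element and no point scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Definitions}
We work over an algebraically closed field $k$. The letter $A$ denotes a finitely generated connected graded $k$-algebra, and $\m=A_{>0}$. Modules and ideals are graded, elements and maps are homogeneous, and $\Hom$ and $\Ext$ are summed over all degrees. For a module $M$ on either side we put
\[ E^iM=\Ext^i_A(M,A),\qquad M^\vee=E^0M,\qquad j(M)=\inf\{i\mid E^iM\neq0\}. \]

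\begin{definition}[\cite{AS}]
$A$ is \emph{regular of dimension $d$} if it has global dimension $d$ and finite GK-dimension, and if on both sides $E^ik=0$ for $i\neq d$ and $E^dk\cong k(l)$ for some $l$.
\end{definition}

\begin{definition}
$A$ is \emph{coherent} if its finitely generated left and right ideals are finitely presented. It is \emph{semiprime} if it has no nonzero nilpotent ideal. A noetherian regular algebra is \emph{Cohen--Macaulay} if $j(M)+\GK M=\GK A$ for all finitely generated $M\neq0$. It is \emph{Auslander regular} if $j(N)\geq i$ for all such $M$ and all $N\subset E^iM$.
\end{definition}

Coherence says that the finitely presented modules form an abelian category. It is the usual hypothesis under which one attaches a noncommutative projective scheme to $A$ \cite{Po,MU}.

It has been expected since \cite{AS} that a self-dual resolution and polynomial growth force a graded algebra to be a noetherian domain with the homological properties of a polynomial ring. See \cite{Ro} for a survey.

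\begin{remark}
The known cases of this expectation rest on explicit knowledge of the algebras.
\begin{itemize}
\item De Thanhoffer de V\"olcsey and Presotto \cite{dTP} treat a relative version in dimension two, the generalized preprojective algebra of a Frobenius pair of rank four. They prove that it is noetherian by degenerating to a single algebra and computing central elements there.
\item In dimension three, Artin, Tate and Van den Bergh \cite{ATV1,ATV2} classify the algebras generated in degree one and use a normal element.
\item In dimension four there is no complete classification; see \cite{In} for recent progress. If $A$ is generated in degree one and already known to be noetherian, then it is a domain (\cite[Theorem 3.9]{ATV2}, \cite[Corollary 1.5]{LPWZ}). This is the closest earlier result. Whether regular algebras are Auslander regular is a question of Levasseur \cite{Le}.
\item Bondal conjectured that regular algebras are coherent, even without the growth condition. This is true in dimension two \cite{Pi}. Without the growth condition it fails in dimension four and higher \cite{Ge}.
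\end{itemize}
\end{remark}

\subsection{Statement of the Results}
From now on $A$ is a \emph{coherent regular algebra of dimension four with $\GK A\leq4$}. The last condition is automatic when $A$ is generated in degree one (Lemma \ref{lem:descartes}).

The main step occupies \S\S\ref{sec:division}--\ref{sec:domain}.

\begin{theorem*}[see \ref{thm:domain}]
If $A$ is semiprime, then it is a domain. It suffices that $A$ has no right ideal of GK-dimension two whose square is zero.
\end{theorem*}

No chain condition is assumed here, so Goldie's theorem is not available. A priori $A$ could be a prime ring containing an ideal of infinite matrices. Most of the work goes into excluding this.

In \S\ref{sec:noetherian} we obtain the remaining properties.

\begin{theorem*}[see \ref{thm:main} and \ref{cor:main}]
If $A$ is semiprime, then it is a noetherian, Auslander regular, Cohen--Macaulay domain of GK-dimension four. In particular, a regular algebra of dimension four generated in degree one is noetherian if and only if it is coherent and semiprime.
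\end{theorem*}

This falls short of the full expectation in dimension four, since we do not prove that coherence and semiprimeness are automatic. It shows that a counterexample generated in degree one is either not coherent, or contains a square-zero right ideal of GK-dimension two.

The proof runs as follows. Coherence gives $A$ a left and a right graded division ring of fractions, both of Hochschild dimension four (\S\ref{sec:division}). Zero divisors can then arise in two ways: from a nonzero kernel of rank zero, or from the two division rings being different. Kernels of GK-dimension at most two are excluded by Hilbert series (\S\ref{sec:kernels}). A kernel of GK-dimension three yields a module that is generated in arbitrarily negative degrees (\S\ref{sec:negative}), and this forces the Hochschild dimension down to three. A duality for derived tensor products then identifies the two division rings (\S\ref{sec:domain}).

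Three ideas are borrowed. The use of Hilbert series in the double Ext spectral sequence comes from \cite{ATV2}. The passage of bimodule duality to a division ring of fractions comes from \cite{YZ}. The truncation in Lemma \ref{lem:nopoints} is modelled on the positivity argument of Eisenbud and Schreyer \cite{ES}.

\section{Preliminaries}\label{sec:prelim}

We call a module \emph{finite} if it is finitely presented. Finite modules form an abelian category, they have finite resolutions by finite free modules, and each $E^i$ preserves finiteness. We write $M^*$ for the graded $k$-dual. Statements are given for one side and used for both.

\subsection{Hilbert series}
The minimal free resolution of $k$ consists of finite modules, and $l>0$ \cite[Proposition 3.1]{SZ}. Its dual resolves $k(l)$. Hence for every right module $M$
\begin{equation}\label{eq:exttor}
\Ext^i_A(k,M)_n\cong\Tor^A_{4-i}(M,k)_{n+l}.
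\end{equation}
Moreover $h_A(t)=1/p(t)$ with $p\in\mathbb Z[t]$ and $t^lp(1/t)=p(t)$. The zeros of $p$ are roots of unity, and $g=\GK A$ is the order of the zero at $1$ \cite[\S2]{ATV2}. The symmetry of $p$ shows that $g$ is even.

\begin{lemma}\label{lem:descartes}
A regular algebra of dimension four generated in degree one has GK-dimension at most four.
\end{lemma}
\begin{proof}
By self-duality the relations have degrees between $2$ and $l-2$. So $p=1-nt+\sum t^{b_i}-nt^{l-1}+t^l$ has four sign changes, and Descartes' rule applies.
\end{proof}

For finite $M$ we have $h_M=q_M/p$, where $q_M\in\mathbb Z[t^{\pm1}]$ records a free resolution. Let $\delta(M)=\GK M$ be the order of the pole of $h_M$ at $1$, so that $\delta(M)=0$ means $\dim_kM<\infty$. The Hilbert function of $M$ is eventually a quasi-polynomial of degree $\delta(M)-1$. For $\delta(M)\leq s\leq g$ let $e_s(M)$ be the value of $q_M/(1-t)^{g-s}$ at $1$. This is a nonnegative integer, additive on exact sequences, and positive exactly when $M\neq0$ and $\delta(M)=s$. We put $\rk M=e_g(M)$ and $\varepsilon=\lim_{t\to1}(1-t)^gh_A(t)$.

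Dualizing a free resolution gives
\begin{equation}\label{eq:euler}
\sum_i(-1)^ih_{E^iM}(t)=t^{-l}h_M(1/t).
\end{equation}
So if $M$ and all $E^iM$ have $\delta\leq s$, then $\sum_i(-1)^ie_s(E^iM)=(-1)^se_s(M)$.

If $M$ is a finite right module with $\pd M\leq r$, the end of its resolution gives
\begin{equation}\label{eq:top}
\Tor_r^A(M,N)\cong\Hom_A(E^rM,N),\qquad \Ext^r_A(M,M')\cong M'\otimes_AE^rM
\end{equation}
for all left modules $N$ and right modules $M'$.

\subsection{Duality}
We use two standard facts, neither of which requires $A$ to be noetherian. First, $A$ has a finite resolution by finite free bimodules, and
\begin{equation}\label{eq:cy}
\RHom_{A^e}(A,A^e)\cong A^\mu(l)[-4]
\end{equation}
for a graded automorphism $\mu$ \cite[Lemma 1.2]{RRZ}. Second, local duality (\cite[Theorem 5.1]{VdB}, \cite[\S3]{MM}) gives for finite $M$
\begin{equation}\label{eq:local}
H^i_\m(M)^*\cong(E^{4-i}M)(-l),
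\end{equation}
up to a twist by a graded automorphism.

\begin{lemma}\label{lem:torsion}
Let $M$ be finite. Then $H^0_\m(M)$ and $E^4M$ are finite dimensional. If $\delta(M)\leq1$, then $M$ is noetherian.
\end{lemma}
\begin{proof}
Both modules are locally finite and bounded below, and they are dual by \eqref{eq:local}. Along an ascending chain of finite submodules $M_i\subset M$ the number $e_1(M_i)$ is constant from some $i_0$ on. From then on $M_i/M_{i_0}\subset H^0_\m(M/M_{i_0})$.
\end{proof}

We call a module $M$ \emph{saturated} if it is bounded below and $\Hom_A(k,M)=\Ext^1_A(k,M)=0$. By \eqref{eq:exttor}, a module that is bounded below is saturated if and only if $\pd M\leq2$.

If $M$ has no socle, let $\widetilde M$ consist of the elements of its injective hull which are sent into $M$ by a power of $\m$. Then
\[ \widetilde M/M=H^1_\m(M),\qquad \Hom_A(k,\widetilde M)=\Ext^1_A(k,\widetilde M)=0. \]
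The module $\widetilde M$ need not be bounded below.

\section{The two division rings of $A$}\label{sec:division}

Let $\p_l$ be the union of the finite left ideals of rank zero. Let $S_l$ be the set of homogeneous elements outside $\p_l$, and put $B_l=A/\p_l$. Define $\p_r$, $S_r$ and $B_r$ in the same way with right ideals.

\begin{lemma}\label{lem:ore}
$\p_l$ is a two-sided ideal, $B_l$ is a domain, and $S_l$ is a left denominator set. An element lies in $\p_l$ if and only if it is killed on the left by an element of $S_l$. The ring $Q_l=S_l^{-1}A$ is flat as a right $A$-module, it is the graded left and right quotient ring of $B_l$, and $\rk N=\dim_{Q_l}Q_l\otimes_AN$ for finite left modules $N$.
\end{lemma}
\begin{proof}
A finite left ideal has rank $0$ or $1$. Those of rank $0$ are stable under sums and right multiplications. So $\p_l$ is an ideal, $S_l$ consists of the $s$ with $\rk As=1$, and every finite left ideal of rank one meets $S_l$.

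Right multiplication by $s\in S_l$ has a kernel of rank zero, so it preserves ranks. Hence $S_l$ is multiplicative. For any $a$, the finite left ideal $\{b\mid ba\in As\}$ has rank one, which gives the Ore condition. If $a\in\p_l$, its left annihilator has rank one and meets $S_l$. This applies in particular when $as=0$, so $S_l$ is a left denominator set and $\ker(A\to Q_l)=\p_l$.

A graded domain of finite GK-dimension is an Ore domain on both sides. The formula for the rank follows by localizing a free resolution.
\end{proof}

Likewise we obtain $Q_r=AS_r^{-1}$, which is flat as a left module. We do not know yet that $\p_l=\p_r$. In the rest of this section we drop the index $l$.

\begin{lemma}\label{lem:reciprocity}
\begin{enumerate}
\item $Q$ has a finite resolution by finite free bimodules, and $\Ext^4_{Q^e}(Q,Q^e)\neq0$.
\item If $J$ is a two-sided ideal with $J\not\subset\p$, then $J\otimes_AQ\to Q$ is bijective.
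\end{enumerate}
\end{lemma}
\begin{proof}
Let $A\to C$ be a map of graded algebras, and let $F$ be a finite free bimodule resolution of $A$. The complex $Q\otimes_AF\otimes_AC$ consists of finite free $Q$-$C$-bimodules and represents $Q\Lt_AC$. Its dual over $Q\otimes C^{op}$ is $C\otimes_A\Hom_{A^e}(F,A^e)\otimes_AQ$. The automorphism $\mu$ preserves $\p$ and so extends to $Q$. Hence \eqref{eq:cy} gives
\[ \RHom_{Q\otimes C^{op}}(Q\Lt_AC,\,Q\otimes C)\cong C\Lt_AQ\,(l)[-4] \]
as complexes of vector spaces. For (1) take $C=Q$ and use $Q\Lt_AQ=Q$. For (2) take $C=A/J$. Then $Q\Lt_AC=Q/QJ=0$, and so $C\Lt_AQ=0$.
\end{proof}

Part (2) has content because $Q$ is not known to be flat as a left module.

\begin{proposition}\label{prop:growth}
$\GK B>2$. If $\GK B\leq3$, then the division algebra $Q_0$ satisfies no polynomial identity.
\end{proposition}
\begin{proof}
We first claim that $Q_0$ cannot be finite dimensional over a center $Z$ of transcendence degree at most $2$. Such a $Z$ is a filtered union of smooth algebras of dimension at most $2$, so it has flat dimension at most $2$ over $Z^e$. The bimodule $Q_0$ is a summand of $Q_0\otimes_ZQ_0$, so the same bound holds for $Q_0$. Now either $Q=Q_0$ or $Q=Q_0[z^{\pm1};\sigma]$. In the second case there is an exact sequence of bimodules
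\[ 0\to Q\otimes_{Q_0}Q\to Q\otimes_{Q_0}Q\to Q\to0,\qquad 1\otimes1\mapsto1\otimes1-z\otimes z^{-1}. \]
So $Q$ has flat dimension at most $3$ over $Q^e$. This contradicts Lemma \ref{lem:reciprocity}(1) and proves the claim.

Suppose $\GK B\leq2$. If $\dim B_m\geq2$ for some $m$, then $\dim B_{mn}\geq n+1$, by Hopf's lemma on bilinear maps without zero divisors. So $Q_0=k$ or $\GK B=2$. In the second case $Q_0$ is a field of transcendence degree one, by the theorem of Artin and Stafford on finitely generated graded domains of GK-dimension two \cite[Theorem 0.1]{ASt}. Both cases contradict the claim.

Suppose that $Q_0$ satisfies a polynomial identity. By Kaplansky's theorem and the claim, its center $Z$ contains three algebraically independent elements. Let $U$ be spanned by these and $1$. Choose $0\neq s\in B_m$ with $Us\subset B_m$. Then $B_{mn}\supset(Us)^n=U_1\cdots U_ns^n$, where the $U_i\subset Z$ are conjugates of $U$. So $\GK B\geq4$ follows from this statement:
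\begin{quote}
if each $U_i\subset Z$ is spanned by $1$ and $d$ algebraically independent elements, then $\dim U_1\cdots U_n\geq\binom{n+d}{d}$.
\end{quote}
We prove it for all fields $Z\supset k$, by induction on $n+d$. It is clear if $nd=0$. Choose an irreducible affine variety $X$ with coordinate ring in $Z$, such that each $U_i$ defines a flat map $X\to\mathbb A^d$. Take $0\neq u\in U_1$ with a zero on $X$, and a component $D$ of its zero locus. By flatness each $U_i|_D$ contains $d-1$ algebraically independent elements. The restriction of $U_1\cdots U_n$ to $D$ thus has dimension at least $\binom{n+d-1}{d-1}$. Its kernel contains $uU_2\cdots U_n$, of dimension at least $\binom{n+d-1}{d}$.
\end{proof}

Since $g$ is even and at most $4$, it follows that $g=4$.

\begin{lemma}\label{lem:rankE3}
$\rk E^3M=0$ for every finite module $M$.
\end{lemma}
\begin{proof}
Let $M$ be a right module. Dividing by $H^0_\m(M)$ does not change $E^3M$, so we may assume $\pd M\leq3$.

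The functor $\Hom_A(-,Q)=\Hom_Q(Q\otimes_A-,Q)$ is exact. So $Q$ is the injective hull of the left module $B$, and $\widetilde B\subset Q$. A nonzero element of $\widetilde B$ of degree $-m<0$ would embed $B_n$ in $B_{n-m}$ for all large $n$, against $\GK B>2$. Hence $\widetilde B$ is saturated, and by \eqref{eq:top}
\[ \Hom_A(E^3M,\widetilde B)=\Tor^A_3(M,\widetilde B)=0. \]
If $E^3M$ had positive rank, it would have a nonzero map to $Q$. Clearing denominators on the right would give a nonzero map to $B$.
\end{proof}

\section{Kernels of GK-dimension at most two}\label{sec:kernels}

\begin{lemma}\label{lem:nopoints}
A finite saturated module $M$ with $\delta(M)\leq1$ is zero. So is a finite submodule of a free module with $\delta\leq1$.
\end{lemma}
\begin{proof}
Let $M$ be a right module, and put $B=B_r$ and $h=h_B$. By Proposition \ref{prop:growth} we can let $t\to1^-$ along a sequence on which $(1-t)^2h(t)\to\infty$. All estimates below refer to this sequence.

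Tensor the minimal resolution of $M$ with $B$. This gives a complex $X_2\to X_1\to X_0$ of free right $B$-modules. It becomes exact over $Q_r$, so its homology is torsion and $H_2(X)=0$. The module $H_0(X)$ is a quotient of $M$, and $(1-t)^3$ divides $q_M$. Hence
\[ h_{H_1(X)}=h_{H_0(X)}-q_Mh=o\big((1-t)h\big). \]

Fix $n$, and let $X'\subset X$ be the subcomplex spanned by the generators of degree at most $n$. Let $r_i$ be the rank of $H_i(X')$ over $B$. The module $H_0(X')$ contains a free module on $r_0$ of its generators, so its Hilbert series is at least $r_0t^{n+1}h$. Next we have an exact sequence
\[ 0\to H_2(X/X')\to H_1(X')\to H_1(X). \]
Its first term has rank $r_1$ and lies in a free module generated in degrees greater than $n$. It projects injectively to the sum of $r_1$ of the summands, so its Hilbert series is at most $r_1t^{n+1}h$.

Write $q_M=\sum q_jt^j$. Taking the Euler characteristic of $X'$ we find
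\[ \sum_{j\leq n}q_jt^{j-n-1}\geq r_0-r_1-o(1-t),\qquad \sum_{j\leq n}q_j=r_0-r_1. \]
Therefore $c_n=\sum_{j\leq n}(n+1-j)q_j\geq0$. But $\sum c_nt^n=q_M/(1-t)^2$ is a Laurent polynomial which vanishes at $1$. So $q_M=0$ and $M=0$.

If $M$ lies in a finite free module $F$, apply this to the preimage of $H^0_\m(F/M)$ in $F$.
\end{proof}

\begin{definition}
The \emph{iterated kernels} are the members of the smallest class of modules that contains $A$ and is closed under shifts, finite direct sums and kernels of maps.
\end{definition}

\begin{lemma}\label{lem:kernels}
Let $K$ be a right iterated kernel.
\begin{enumerate}
\item $K$ is finite and saturated, and it embeds in a finite free module.
\item $E^2K$ is finite dimensional and $\rk E^1K=0$.
\item $\Tor^A_i(K,N)=0$ for $i>0$ and $N$ saturated. If $N$ is also finite, then $h_{K\otimes_AN}=h_Kh_N/h_A$.
\item $K^\vee$ is an iterated kernel of the same rank as $K$, and it is nonzero if $K$ is.
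\item The natural map $K\otimes_AK^\vee\to\End K$ has a finite dimensional kernel.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear by induction. For (2) and (3) it is enough to treat an exact sequence $0\to K\to K'\to F\to M\to0$, with $F$ free and the claims known for $K'$. For $i\geq1$ it gives exact sequences
\begin{gather*}
E^iK'\to E^iK\to E^{i+2}M,\\
\Tor_{i+2}(M,N)\to\Tor_i(K,N)\to\Tor_i(K',N).
\end{gather*}
Now use Lemmas \ref{lem:torsion} and \ref{lem:rankE3}, and $\pd N\leq2$.

The dual of any finite module is the kernel of a map of finite free modules. So (4) follows from (1), (2) and \eqref{eq:euler}.

For (5), use $\RHom(K,K)=K\Lt_A\RHom(K,A)$ and $\pd K\leq2$. They show that the kernel is a subquotient of $\Tor_2(K,E^1K)=\Hom(E^2K,E^1K)$. This is finite dimensional by (2) and Lemma \ref{lem:torsion}.
\end{proof}

\begin{proposition}\label{prop:two}
Every nonzero iterated kernel has $\delta\geq3$.
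\end{proposition}
\begin{proof}
By Lemma \ref{lem:nopoints} we need only exclude $\delta=2$. We write $e=e_2$ and begin with two observations on iterated kernels $K_1,K_2$ with $\delta=2$.

(a) \emph{If $K_1$ contains no nonzero iterated kernel with smaller $e$, then every nonzero map $K_1\to K_2$ is injective.} Otherwise its image has $\delta\leq1$, against Lemma \ref{lem:nopoints}.

(b) \emph{If $e(K_1)=e(K_2)$, then every injective map $K_1\to K_2$ is bijective.} Indeed, the cokernel $M$ has $\delta\leq1$ and no socle. The module $E^3M$ is a quotient of $E^2K_1$, so it is finite dimensional. By \eqref{eq:local}, $\widetilde M$ is finite and saturated, and hence zero.

Suppose that there is a right iterated kernel $K$ with $\delta=2$, and choose one with $e(K)$ minimal. By (a) and (b) its nonzero endomorphisms are invertible, so $\End K=k$.

We claim that evaluation $K^\vee\otimes_kK\to A$ is injective. Let $f_1,\dots,f_n\in K^\vee$ be linearly independent, and suppose that $\bigoplus K(-\deg f_i)\to A$ has a nonzero kernel. Inside that kernel choose a nonzero iterated kernel $K_1$ with $e(K_1)$ minimal. Each projection of $K_1$ to a summand is zero or bijective, by (a), (b) and the choice of $K$. Since $\End K=k$, this gives a linear relation among the $f_i$. The claim follows.

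Thus $h_Kh_{K^\vee}\leq h_A$. Hence $\delta(K^\vee)=2$ and $\varepsilon\,e(K)e(K^\vee)\leq1$. On the other hand, for every left iterated kernel $K'$ with $\delta=2$, Lemma \ref{lem:kernels}(3) and Nakayama's lemma give
\[ \varepsilon\,e(K)e(K')=\dim_kK\otimes_AK'\geq1. \]
So $e(K^\vee)$ is minimal among left iterated kernels, and $K\otimes_AK^\vee$ is one dimensional. It lies in degree $a$, the sum of the initial degrees of $K$ and $K^\vee$. The claim shows that $a\geq0$. We have obtained
\begin{equation}\label{eq:product}
h_Kh_{K^\vee}=t^ah_A.
\end{equation}
The same argument for $K^\vee$ gives $e(K^{\vee\vee})=e(K)$. By \eqref{eq:euler} we have $e(K)\leq e(K^\vee)\leq e(K^{\vee\vee})$, so $e(K)=e(K^\vee)$.

Now put $t=\exp(-s)$ and expand at $s=0$:
\begin{gather*}
h_K=\gamma s^{-2}(1+\alpha s+\cdots),\qquad h_{K^\vee}=\gamma s^{-2}(1+\beta s+\cdots),\\
h_A=\varepsilon s^{-4}(1+\tfrac l2s+\cdots).
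\end{gather*}
Here $\gamma>0$, and the last expansion comes from the symmetry of $p$. Equation \eqref{eq:product} says that $\alpha+\beta=l/2-a$. Then \eqref{eq:euler} gives
\[ h_{E^1K}=\gamma(\alpha+\beta-l)s^{-1}+O(1)=-\gamma(a+l/2)s^{-1}+O(1). \]
This is negative for small $s>0$, which is absurd.
\end{proof}

\section{Modules generated in arbitrarily negative degrees}\label{sec:negative}

In this section we suppose that $N$ is a finite left module with $\delta(E^3N)=3$. The consequences will be used twice to reach a contradiction.

We may assume that $N$ has no socle. By \eqref{eq:local} the right module $H=\widetilde N^*$ is locally finite, and it is an extension of $N^*$ by a twist of $(E^3N)(-l)$. In particular each $H_{\geq n}$ is finite. Let $G$ be the quotient of $H$ by the sum of its finite submodules with $\delta\leq2$, and put $P=(G^*)_{\geq0}$.

\begin{lemma}\label{lem:G}
\begin{enumerate}
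\item $G\neq0$ and $G=G\m$. So $G_{\leq n}$ generates $G$ for every $n$.
\item If $M$ is finite and $\delta(M)\leq2$, then $\Hom(M,G)=0$. In particular $G$ has no socle.
\item The left module $P$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $G\neq0$ because $\delta(E^3N)=3$, and $H=H\m$ because $\widetilde N$ has no socle.

A map $M\to G$ factors through $H/H'$ for a finite submodule $H'$ with $\delta(H')\leq2$. The preimage in $H$ of its image is again finite with $\delta\leq2$. This proves (2).

It follows that $G^*=\m G^*$, so $P$ is finitely generated. It lies in $\widetilde N_{\geq0}$, which is finite by \eqref{eq:local}.
\end{proof}

For a set $U$ of homogeneous elements of $G$, or the subspace that they span, put
\[ \lambda(U)=\min\{e_3(A/J)\mid J\subset\ann U\text{ a finite right ideal of rank one}\}, \]
with $\min\emptyset=\infty$. This number depends only on $\ann U$, and it grows with $U$.

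\begin{lemma}\label{lem:lambda}
\begin{enumerate}
\item If $U'\subset U$, $\ann U'\neq\ann U$ and $\lambda(U)<\infty$, then $\lambda(U')<\lambda(U)$.
\item If $\lambda(U)\leq m$, then $\ann U$ is the annihilator of at most $m$ elements of $U$. If $\lambda(U)>m$, then some subset of at most $m+1$ elements has $\lambda>m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ realize $\lambda(U)$, and choose $a\in\ann U'$ and $v\in U$ with $va\neq0$. Multiplication by $v$ is a nonzero map $(J+aA)/J\to G$. So $e_3((J+aA)/J)\geq1$ by Lemma \ref{lem:G}(2), and (1) follows. For (2), pick elements of $U$ one at a time so that the annihilator shrinks at each step, and apply (1).
\end{proof}

\begin{proposition}\label{prop:infinite}
If $\delta(P)\leq1$, then $\lambda(G_{\leq n})=\infty$ for all $n$.
\end{proposition}
\begin{proof}
There is an $r$ with $\dim G_n\leq r$ for $n\leq0$. Suppose that $\lambda(G_{\leq n})$ is finite for some $n$. Then it takes a constant value $m$ for $n\ll0$. By Lemma \ref{lem:lambda}(1), $\mathfrak a=\ann G_{\leq n}$ does not depend on $n\ll0$. It follows that $\mathfrak a$ is a two-sided ideal, and that $G\mathfrak a=0$.

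By Lemma \ref{lem:lambda}(2), $\mathfrak a$ is the annihilator of at most $m$ elements, whose degrees can be taken as negative as we like. So every graded piece of $C=A/\mathfrak a$ has dimension at most $mr$.

We now use the theorem of Small, Stafford and Warfield \cite{SSW} on affine algebras of GK-dimension at most one. It says that the prime radical $\mathfrak n$ of $C$ is nilpotent, and that $C/\mathfrak n$ is a finitely generated module over its noetherian center. Hence $C/\mathfrak n$ has a central element $z$ of positive degree that generates an ideal of finite codimension.

Let $i\geq0$ be maximal with $\mathfrak n^i\neq0$, and put $V=G\mathfrak n^i$. This is a $C/\mathfrak n$-module. It is unbounded below, since no nonzero element of $C$ kills any $G_{\leq n}$. It has no socle, so $z$ is an injective endomorphism of $V$. As $V$ is locally finite, $z$ is bijective in all sufficiently negative degrees. Therefore $W=\bigcap_jVz^j$ is a nonzero submodule of $G$ on which $z$ is bijective.

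The module $(W^*)_{\geq0}$ is a quotient of $P$, so it is finite by Lemma \ref{lem:torsion}. By \eqref{eq:exttor}, $\Tor_i(W,k)^*=\Ext^i(k,W^*)$ then vanishes in large degrees. But $z$ makes $\Tor_i(W,k)$ periodic, so it is zero for all $i$. Hence $W_{\geq0}$ is a nonzero finite module with bounded Hilbert function. This contradicts Lemma \ref{lem:G}(2).
\end{proof}

\section{$A$ is a domain}\label{sec:domain}

In this section we assume:
\begin{equation}\tag{$*$}
\text{$A$ has no right ideal of GK-dimension two whose square is zero.}
\end{equation}
This holds if $A$ is semiprime. It is used only in the next lemma.

\begin{lemma}\label{lem:nocurves}
Every nonzero finite right ideal of $A$ has $\delta\geq3$.
\end{lemma}
\begin{proof}
Otherwise, by Lemma \ref{lem:nopoints}, there is a finite right ideal $Z$ with $\delta(Z)=2$. Choose one with $e_2(Z)$ minimal. Enlarging it by $H^0_\m(A/Z)$, we may assume that it is saturated. Every nonzero map $Z\to A$ is injective, since otherwise its image has $\delta\leq1$. In particular $\End Z$ is a domain. By $(*)$ there is a $u\in Z$ with $uZ\neq0$. Left multiplication by $u$ is a nonzero endomorphism $c$ of $Z$ of positive degree.

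Put $K=Z^\vee$, a nonzero left iterated kernel. The map $f\mapsto f(u)$ embeds $K$ in $A$. Its image lies in $\p_l$: otherwise some $f(u)A$, which has $\delta=2$, would map onto a shift of $B_l$, against Proposition \ref{prop:growth}. So $\rk K=0$. By Proposition \ref{prop:two}, $\delta(K)=\delta(K^\vee)=3$. Parts (3) and (5) of Lemma \ref{lem:kernels} then show that the Hilbert function of $\End K$ is unbounded. We show that it is bounded.

By Lemma \ref{lem:kernels}(3), $Z\otimes_AK$ has bounded Hilbert function. So it has finite rank over $k[c]$, and its image $I\subset\End Z$ is a torsion-free $k[c]$-module with bounded Hilbert function. Each $\psi\in\End K$ gives a $k[c]$-linear map
\[ \psi':Z\otimes_AK\to I,\qquad x\otimes f\mapsto x\,\psi(f). \]
Such a map is determined by its values on a fixed finite set of elements. It remains to see that $\psi'=0$ implies $\psi=0$.

Let $f\neq0$ lie in the image of $\psi$. If $\psi'=0$, then $Zf(Z)=0$. So the right ideal $f(Z)Z=f(Z^2)$ has square zero. It is nonzero and lies in $f(Z)$, so its GK-dimension is two by Lemma \ref{lem:nopoints}. This contradicts $(*)$.
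\end{proof}

\begin{proposition}\label{prop:three}
There is no nonzero iterated kernel of rank zero, on either side.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:kernels}(4) it suffices to treat right modules. Suppose that such a kernel $K$ exists, and choose one with $e_3(K)$ minimal. By Proposition \ref{prop:two}, $\delta(K)=\delta(K^\vee)=3$.

An endomorphism of $K$ that is not injective has an image with $\delta\leq2$, so it is zero by Lemma \ref{lem:nocurves}. Hence $\delta(K/cK)\leq2$ for all nonzero $c\in\End K$. By Lemma \ref{lem:kernels}, the image $I$ of $K\otimes_AK^\vee$ in $\End K$ has a Hilbert function that is eventually a quasi-polynomial of degree one.

\emph{Step 1: $\GK B_r\leq3$.} Take $0\neq c\in I$. Every map $K\to A$ has its image in $\p_r$, so $cK\subset K\p_r$. Thus $K\otimes_AB_r$ is a quotient of $K/cK$. Moreover $\Tor_2(K,B_r)=\Hom(E^2K,B_r)=0$. For $0<t<1$ we get
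\[ q_K(t)h_{B_r}(t)\leq h_{K\otimes_AB_r}(t)=O\big((1-t)^{-2}\big). \]
Since $q_K\sim e_3(K)(1-t)$, the assertion follows.

\emph{Step 2: the module $G$ is bounded in negative degrees.} There is an exact sequence $0\to K^\vee\to F\to F'\to N\to0$ with $F,F'$ finite free, and so $E^3N=E^1(K^\vee)$. By \eqref{eq:euler},
\[ e_3(E^3N)=e_3(K^\vee)+e_3(K^{\vee\vee})>0. \]
Hence \S\ref{sec:negative} provides modules $G$ and $P$.

Let $\phi:K\to G$ be nonzero, of degree $-n$. Then $\phi c\neq0$ for all nonzero $c\in I$, by Lemma \ref{lem:G}(2). So $\phi$ embeds $I_{n+i}$ in the finite dimensional space $\Hom(K,G)_i$, for every $i$. Since $I$ grows linearly, this bounds $n$. Thus $\Hom(K,G)_{-n}=0$ for $n\gg0$.

Also $\Ext^2(K,G)=G\otimes_AE^2K=0$, because $G=G\m$ and $E^2K$ is finite dimensional. So for $n\gg0$ the coefficient of $t^n$ in $q_Kh_P$ is
\[ \sum_i(-1)^i\dim\Ext^i(K,G)_{-n}\leq0. \]
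If $\delta(P)\geq2$, then $q_Kh_P\to+\infty$ as $t\to1^-$, which is impossible. Hence $\delta(P)\leq1$, say $\dim G_n\leq r$ for $n\leq0$.

\emph{Step 3: $(Q_r)_0$ satisfies a polynomial identity.} By Proposition \ref{prop:infinite}, for each pair $\alpha=(s,j)\in S_r\times\mathbb N$ there are $n_\alpha\leq-j$ and $v_\alpha\in G_{n_\alpha}$ with $v_\alpha s\neq0$. Write $(s,j)\leq(s',j')$ if $s'\in sA$ and $j\leq j'$. By the Ore condition the pairs form a directed set. Choose an ultrafilter on it that contains all sets $\{\alpha\mid\alpha\geq\alpha_0\}$.

Let $\mathcal G$ be the degreewise ultraproduct of the modules $G(n_\alpha)$, and let $k'$ be the corresponding ultrapower of $k$. Then $A$ acts $k'$-linearly on $\mathcal G$, and $\dim_{k'}\mathcal G_i\leq r$ for all $i$. The element $(v_\alpha)\in\mathcal G_0$ is killed by no element of $S_r$. So $(\mathcal GS_r^{-1})_0\neq0$.

Any finite subset of this space lies in $\mathcal G_{\deg s}s^{-1}$ for some $s$, so its dimension over $k'$ is at most $r$. The division algebra $(Q_r)_0$ acts on it, and therefore embeds in a matrix algebra over $k'$.

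Steps 1 and 3 contradict Proposition \ref{prop:growth}.
\end{proof}

\begin{theorem}\label{thm:domain}
If $(*)$ holds, then $A$ is a domain.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:three}, left multiplication by an element of $S_r$ and right multiplication by an element of $S_l$ are injective. Every element of $\p_r$ is killed on the right by an element of $S_r$. So if $\p_l=\p_r$, then $\p_r=0$ and we are done.

Suppose that $\p_l\neq\p_r$. What follows uses only Proposition \ref{prop:three} and \S\ref{sec:division}, which are symmetric. So we may assume that there is a $y\in\p_l\setminus\p_r$. It is killed on the left by an element of $S_l$, and that element lies in $\p_r$. Hence we can choose $x\in\p_r\setminus\p_l$ with $e_3(xA)$ minimal.

Put $J=AxA$. By Lemma \ref{lem:reciprocity}(2), the element $yx\otimes1$ vanishes in $J\otimes_AQ_l=(J/J\p_l)\otimes_{B_l}Q_l$. So $yxs\in J\p_l=Ax\p_l$ for some $s\in S_l$. Thus
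\begin{equation}\label{eq:loewy}
yxsA\subset a_1xI+\dots+a_nxI
\end{equation}
for some $a_i\in A$ and some finite right ideal $I\subset\p_l$.

Let $\mathcal T$ be the quotient of the category of finite right modules with $\delta\leq3$ by the subcategory with $\delta\leq2$. Its objects have finite length, because $e_3$ is additive. Let $M\subset xA$ be a finite submodule.
\begin{itemize}
\item If $M\not\subset\p_l$, then $M=xA$ in $\mathcal T$, by the choice of $x$.
\item If $M\subset\p_l$, then $M\neq xA$ in $\mathcal T$, because $xA/M$ maps onto a shift of $B_l$ and $\GK B_l>2$.
\end{itemize}
It follows that $xsA=xA\neq0$ in $\mathcal T$, and that $xI$ lies in the radical of $xA$.

Let $\ell$ be the Loewy length of $xA$ in $\mathcal T$. The right side of \eqref{eq:loewy} is a quotient of a sum of shifts of $xI$, so its Loewy length is less than $\ell$. The left side is isomorphic to a shift of $xsA$, because $y\in S_r$, so its Loewy length is $\ell$. This is a contradiction.
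\end{proof}

\section{$A$ is Cohen--Macaulay and noetherian}\label{sec:noetherian}

In this section $A$ is a domain, so $Q_l=Q_r=Q$ is flat and injective on both sides. Hence $\rk E^iM=0$ for $i>0$. Also $M^\vee=0$ whenever $\rk M=0$.

\begin{lemma}\label{lem:E3}
$\delta(E^3N)\leq2$ for every finite module $N$.
\end{lemma}
\begin{proof}
Otherwise we have $G$ and $P$ as in \S\ref{sec:negative}. Call $m$ \emph{good} if $\dim A_m\geq\eta m^3$. We can choose $\eta>0$ and $w$ so that every $w$ consecutive large integers include a good one, and $A$ is generated in degrees at most $w$. Put $c=\sum_{0\leq i<w}\dim G_i$.

For $n<0$ and a subspace $U\subset G_n$ we have
\begin{equation}\label{eq:count}
\dim U\leq c\,\lambda(U).
\end{equation}
Indeed, let $0\neq v\in U$. As $G$ has no socle, there is a product $a$ of generators with $0\neq va\in G_i$ and $0\leq i<w$. The kernel of $a$ on $U$ has codimension at most $c$. If $\lambda(U)<\infty$, this kernel has smaller $\lambda$ by Lemma \ref{lem:lambda}(1), and \eqref{eq:count} follows by induction.

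Next let $U$ be a set of homogeneous elements with $\dim G_{m+\deg v}\leq b$ for all $v\in U$. We claim that
\begin{equation}\label{eq:kill}
(m+1)b<\dim A_m\quad\Longrightarrow\quad\lambda(U)\leq m.
\end{equation}
Any $m+1$ elements of $U$ are then killed by some $0\neq a\in A_m$, and $e_3(A/aA)=m$. So Lemma \ref{lem:lambda}(2) applies.

We use \eqref{eq:kill} three times.
\begin{itemize}
\item Take $U=G_{-j}$ with $j$ large, and $m$ good with $j\leq m<j+w$. With \eqref{eq:count} this gives $\dim G_{-j}=O(j)$.
\item Take $U=G_{-j}$ again, and $m$ good with $j^{2/3}\leq m<j^{2/3}+w$. This gives $\dim G_{-j}=O(j^{2/3})$. Since $P$ is finite, it follows that $\delta(P)\leq1$.
\item The dimensions $\dim G_n$ with $n\leq0$ are now bounded. For a large good $m$ we get $\lambda(G_{\leq-m})\leq m$.
\end{itemize}
This contradicts Proposition \ref{prop:infinite}.
\end{proof}

\begin{proposition}\label{prop:cm}
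For every finite module $M\neq0$ we have $\delta(E^iM)\leq4-i$ for $0\leq i\leq4$, and $j(M)=4-\delta(M)$.
\end{proposition}
\begin{proof}
We use the double Ext spectral sequence. Its second page is $T^{p,q}=E^pE^qM$, and its differentials go from $(p,q)$ to $(p+r,q+r-1)$ for $r\geq2$. It converges to $M$ on the diagonal and to zero elsewhere. We know that $T^{0,q}=0$ for $q>0$, that $T^{p,4}=0$ for $p<4$, and that each $T^{4,q}$ is finite dimensional.

We also use the following consequence of \eqref{eq:euler}, obtained by comparing signs as $t\to1^-$:
\begin{equation}\label{eq:sign}
\text{if $E^0Z$ and $E^2Z$ are finite dimensional, then $\delta(Z)\neq2$.}
\end{equation}

Let $Z=E^3M$. The module $E^2Z=T^{2,3}$ embeds in $T^{4,4}$. So $\delta(Z)\leq1$ by \eqref{eq:sign} and Lemma \ref{lem:E3}.

Let $Z=E^2M$. The module $E^1Z=T^{1,2}$ is built from subquotients of $T^{3,3}$ and $T^{4,4}$, so it has $\delta\leq1$. Then \eqref{eq:euler} gives $e_3(E^2Z)=-e_3(Z)$, whence $\delta(Z)\leq2$. This proves the first assertion.

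We now show that $E^iM=0$ for $i<4-\delta(M)$. This is known for $i=0$ and for $\delta(M)=0$.

Let $\delta(M)\leq2$ and $Z=E^1M$. By \eqref{eq:euler}, $\delta(Z)\leq2$. The row $q=0$ vanishes, so $T^{3,1}=T^{4,1}=0$ and $T^{2,1}$ embeds in $T^{4,2}$. Thus $Z$ is saturated, and $\delta(Z)\leq1$ by \eqref{eq:sign}. Lemma \ref{lem:nopoints} gives $Z=0$.

Let $\delta(M)\leq1$ and $Z=E^2M$. By \eqref{eq:euler}, $\delta(Z)\leq1$. The rows $q=0,1$ vanish, so $T^{3,2}=T^{4,2}=0$. Again $Z$ is saturated and hence zero.

Finally, for $s=\delta(M)$, equation \eqref{eq:euler} now gives $e_s(E^{4-s}M)=e_s(M)>0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be a coherent regular algebra of dimension four with $\GK A\leq4$. If $A$ is semiprime, or merely satisfies $(*)$, then $A$ is a noetherian, Auslander regular, Cohen--Macaulay domain of GK-dimension four.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:domain}, $A$ is a domain, and $\GK A=4$ by \S\ref{sec:division}.

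Let $M$ be finite. By Proposition \ref{prop:cm}, $T^{p,q}=0$ for $p<q$. So $M$ has a filtration $M=F^0\supset\dots\supset F^5=0$ by finite submodules, with $F^p/F^{p+1}\subset E^pE^pM$. In particular $\delta(F^p)\leq4-p$.

Put $N=E^pM$, and let $X$ be finite with $\delta(X)<4-p$. Then $j(N)\geq p$ and $j(X)>p$, so
\begin{align*}
\Hom(X,E^pN)&=H^p\RHom(X,\RHom(N,A))\\
&=H^p\RHom(N,\RHom(X,A))=0.
\end{align*}
Hence $F^{4-s}$ is the largest finite submodule of $M$ with $\delta\leq s$.

We prove that $M$ is noetherian by induction on $s=\delta(M)$, the case $s=0$ being clear. Along an ascending chain of finite submodules $M_i$, the number $e_s(M_i)$ is constant from some $i_0$ on. The modules $M_i/M_{i_0}$ then lie in the largest finite submodule of $M/M_{i_0}$ with $\delta\leq s-1$, which is noetherian. So the chain stops.

Thus $A$ is graded noetherian on both sides, and hence noetherian. It is Cohen--Macaulay by Proposition \ref{prop:cm}. A submodule of $E^iM$ has $\delta\leq4-i$ and so $j\geq i$, which is the Auslander condition.
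\end{proof}

\begin{corollary}\label{cor:main}
For a regular algebra of dimension four generated in degree one, the following are equivalent:
\begin{enumerate}
\item it is coherent and semiprime;
\item it is noetherian;
\item it is a noetherian, Auslander regular, Cohen--Macaulay domain.
\end{enumerate}
\end{corollary}
\begin{proof}
Lemma \ref{lem:descartes} and Theorem \ref{thm:main} show that (1) implies (3), which implies (2). Under (2) the algebra is coherent, and it is a domain by \cite[Corollary 1.5]{LPWZ}.
\end{proof}

\end{document}
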